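\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mr}{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\sgn}{sgn}

\title[Mori and Kobayashi--Ochiai for circle actions]{Theorems of Mori and Kobayashi--Ochiai for Hamiltonian circle actions}
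\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove symplectic versions of theorems of Mori and of Kobayashi and Ochiai for closed symplectic $2n$-manifolds with a Hamiltonian circle action, with no condition on the fixed point set. Such a manifold has a non-zero two-point Gromov--Witten invariant through a point, in a class of Chern number at most $n+1$. If its minimal Chern number is $n+1$, it has the homotopy type and the Chern classes of $\CP^n$. We also characterize the cohomology of quadrics, and prove the symplectic Petrie conjecture when the minimal Chern number exceeds $(n+1)/2$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Which theorems about Fano varieties are really theorems of symplectic geometry? Sabatini and Sepe \cite{ss} showed that a positive monotone symplectic manifold with a Hamiltonian torus action of complexity one is simply connected, has Todd genus one and has no odd Betti numbers. For tall spaces of complexity one and for GKM spaces, the comparison with Fano varieties has since been taken much further (see \cite{css,ksz,holmes}). If only a circle acts, these conclusions can fail, since one can multiply the manifolds of \cite{fp} by a sphere. In this paper we show that a single circle is nevertheless enough for two basic results of Fano geometry. One is Mori's theorem \cite{mori} that a Fano $n$-fold is covered by rational curves of anticanonical degree at most $n+1$. The other is the theorem of Kobayashi and Ochiai \cite{ko} that $\CP^n$ and the quadric are the only Fano $n$-folds of index at least $n$.

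We begin with the objects involved. A {\em closed Hamiltonian $S^1$-space} $(M,\omega,\Phi)$ is a closed connected symplectic manifold with a non-trivial action of $S^1=\R/\Z$ generated by a function $\Phi$. The action need not be effective. We write $\dim M=2n$, and call $M$ {\em positive monotone} if $c_1$ is a positive multiple of $[\omega]$. Genus zero Gromov--Witten invariants in a class $A\in H_2(M;\Z)$ are denoted by $\langle\,\cdots\rangle_A$, and $\pt\in H^{2n}(M)$ is the class of a point.

\begin{definition}
The {\em minimal Chern number} $N$ of $(M,\omega)$ is the positive generator of $c_1(\pi_2(M))\subset\Z$. If this group is trivial, we set $N=\infty$.
\end{definition}

\begin{rmk}
If $M$ is simply connected, then $N$ is the largest integer dividing $c_1$. So for a Fano variety it is the index.
\end{rmk}

\begin{mr}
Let $(M,\omega,\Phi)$ be a closed Hamiltonian $S^1$-space of dimension $2n$ with minimal Chern number $N$.
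\begin{enumerate}[leftmargin=*]
\item There are $A\in H_2(M;\Z)$ and $a\in H^*(M;\Q)$ such that
$$\langle \pt,a\rangle_A\neq 0,\qquad 2\le c_1(A)\le n+1,\qquad 0<\omega(A)\le\max\Phi-\min\Phi.$$
In particular, $N\le n+1$.
\item If $N=n+1$, then $M$ is positive monotone and there is a homotopy equivalence $M\to\CP^n$ that preserves all Chern classes.
\item If $N=n\ge3$ and $b_2(M)=1$, then $M$ is simply connected, its Todd genus is one, $c_1^n[M]=2n^n$, and $H^*(M;\C)$ is isomorphic to the cohomology ring of the smooth quadric in $\CP^{n+1}$.
\item If $\frac{n+1}{2}<N<n$ and $b_2(M)=1$, then $b_{2(n+1-N)}(M)\ge2$.
\end{enumerate}
\end{mr}

\begin{rmk}
The example $\CP^{n-1}\times T^2$ shows that the hypothesis on $b_2$ cannot be dropped from (3). Both bounds in (4) are sharp. The Grassmannian $\mathrm{Gr}(2,5)$ has $n=6$, $N=5$ and $b_4=2$, while the Fano threefold $V_5$ has $N=2$ and $b_4=1$. We do not prove that the manifolds in (2) and (3) are diffeomorphic to their models.
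\end{rmk}

Tolman's symplectic generalization of Petrie's conjecture \cite{tolman} concerns closed Hamiltonian $S^1$-spaces whose even Betti numbers are those of $\CP^n$. It is understood in dimension six \cite{tolman} and, for isolated fixed points, in dimension eight \cite{gs,jt}. The Main Result immediately gives the following statement in all dimensions.

\begin{corollary}
Let $(M,\omega,\Phi)$ be a closed Hamiltonian $S^1$-space with $n\ge3$, with $b_{2j}(M)=1$ for $0\le j\le n$, and with $N>(n+1)/2$. Then either $M$ has the homotopy type and the Chern classes of $\CP^n$, or $n$ is odd and $M$ is as in {\rm(3)}. If $M$ has the integral cohomology ring of $\CP^n$, the first alternative holds.
\end{corollary}

Part (1) sharpens McDuff's theorem \cite{mcduff} that closed Hamiltonian $S^1$-spaces are uniruled. That theorem provides an invariant with an unspecified number of insertions, and three-point invariants only under further hypotheses on the action. A two-point invariant is what forces the bound on $c_1(A)$. It also gives a sharp bound on the Gromov width and a symplectic form of the characterization of $\CP^n$ in \cite{cms} (see Corollary \ref{cor:width}).

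Bounds of the type $N\le n+1$ were known in several situations, through index theory \cite{hattori,sabatini} and through the study of pseudo-rotations \cite{cgg,shelukhin}. The closest predecessors of (2) and (3) concern isolated fixed points. In that setting Sabatini \cite{sabatini} computed the Hilbert polynomial for index $n+1$ and $n$. Conclusions about Betti numbers and homotopy type were reached in \cite{gvhs,charton} under additional assumptions, such as low dimension, unimodality of the Betti numbers, or the existence of a toric one-skeleton.

Our tool is the shift operator \cite{bmo,iritani,lj}, an equivariant refinement of Seidel's element \cite{seidel}. It has polynomial coefficients, yet it acts on solutions of the quantum differential equation by explicit rational functions of the isotropy weights. Comparing these two facts at the maximum of $\Phi$ proves (1). Under the hypotheses of (2) and (3), and in a counterexample to (4), the differential equation is hypergeometric. The shift operator then determines the weights at the extrema of $\Phi$, and we read off the remaining statements from these. This step uses the algebraic Mellin transform and the Ore--Sato description of hypergeometric terms (see \cite{ls}); we prove what we need about both.

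Section \ref{sec:basic} collects the background. Section \ref{sec:curves} proves (1) and its first consequences, Section \ref{sec:proj} proves (2), and Section \ref{sec:main} proves (3) and (4).

\section{Basic properties of equivariant quantum cohomology}\label{sec:basic}

From now on $(M,\omega,\Phi)$ is a closed Hamiltonian $S^1$-space. Cohomology has complex coefficients unless others are shown. Let $F_-$ and $F_+$ be the fixed components on which $\Phi$ is minimal and maximal. The equivariant cohomology $H=H^*_{S^1}(M)$ is free over $H^*_{S^1}(\mathrm{point})=\C[\lambda]$, and $H/\lambda H=H^*(M)$ (see \cite{kirwan}). Restriction to the fixed set becomes an isomorphism over the field $K=\C(\lambda)$.

For a fixed component $F$, we write the equivariant Chern roots of its normal bundle as $\xi_j+w_j\lambda$, where the $w_j$ are the non-zero isotropy weights. Signs are chosen so that the weights are positive at $F_-$. We denote by $x$ both $[\omega]$ and its equivariant extension, so that
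$$x|_F=h-\Phi(F)\lambda,\qquad h=[\omega|_F].$$

We use genus zero Gromov--Witten theory as constructed in \cite{hs,hirschi}. For closed symplectic manifolds with a Hamiltonian torus action, this gives equivariant invariants with descendants, which satisfy the Kontsevich--Manin axioms and the virtual localization formula. For positive monotone manifolds the ordinary invariants agree with the integer counts of \cite{ms}, and the quantum product is also defined and associative over $\mathbb F_p$ (see, for instance, \cite{sw}).

Let $(\cdot,\cdot)$ be the equivariant Poincar\'e pairing, and let $z$ be a formal variable. We work with series in $q$ whose real exponents tend to $+\infty$. The quantum product and the operators $\theta$ and $L$ are defined by
\begin{gather*}
(a*b,c)=\sum_A\langle a,b,c\rangle_A\,q^{\omega(A)},\qquad \theta=zq\partial_q+x*{},\\
(La,b)=(a,b)+\sum_{A\ne0}\Big\langle a,\frac{b}{z-\psi}\Big\rangle_A q^{\omega(A)}.
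\end{gather*}
As in \cite{givental}, the inverse of $L$ is the adjoint of $L|_{z\to-z}$, and
\begin{equation}\label{eq:ode}
L\,\theta=(zq\partial_q+x\cup{})\,L .
\end{equation}
This equation determines $L$ recursively. It shows that the coefficients of $L$ are rational in $(\lambda,z)$ and have no pole along $\lambda=0$.

For an integer $w$, set
$$[y;w]=\begin{cases} y(y-z)\cdots(y-(w-1)z) & \text{if } w\ge0,\\ \big((y+z)(y+2z)\cdots(y+|w|z)\big)^{-1} & \text{if } w<0.\end{cases}$$
Then $[y;0]=1$ and $[y;w+w']=[y;w]\,[y-wz;w']$. For a fixed component $F$, put
$$\gamma_F=\prod_j[\xi_j+w_j\lambda;w_j].$$

The next result is \cite[Theorem 3.14]{iritani} in the algebraic setting. Its proof is a localization computation that applies equally here, and we recall it.

\begin{proposition}\label{prop:shift}
There is an operator $\Sh$, linear in $q$ and $z$ and satisfying $\Sh\lambda=(\lambda-z)\Sh$, with the following properties. For $a\in H$, the series $\Sh a$ has coefficients in $H[z]$. For every fixed component $F$,
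\begin{equation}\label{eq:shift}
(L\Sh a)|_F=q^{\Phi(F)}\,\gamma_F\cdot\big((La)|_F\big)\big|_{\lambda\to\lambda-z}.
\end{equation}
\end{proposition}

\begin{proof}
The bundle $Y=S^3\times_{S^1}M\to\CP^1$ carries a Hamiltonian $T^2$-action with the following description. Its weights on the base are $z$ at $0$ and $-z$ at $\infty$. It acts on the fibers over $0$ and $\infty$ through the characters $\lambda-z$ and $\lambda$. Let $\iota_0,\iota_\infty$ be the inclusions of these fibers. The class $x$ induces a class $\Omega\in H^2(Y)$, whose value on the constant section at a point of $F$ is $\Phi(F)$. Define
$$(\Sh a,b)=\sum_\sigma\langle\iota_{0*}a,\iota_{\infty*}b\rangle^Y_\sigma\,q^{\Omega(\sigma)},$$
where $\sigma$ runs over the classes of sections. Each coefficient is an equivariant invariant of the closed manifold $Y$, and hence a polynomial in $\lambda$ and $z$.

A $T^2$-fixed stable map consists of a constant section at a point of some $F$, with trees of spheres attached in the two special fibers. The normal bundle of the section has a summand of degree $-w_j$ for each $j$. Its sections and obstructions contribute $\gamma_F/e_F$, where $e_F=\prod_j(\xi_j+w_j\lambda)$. Moving the two special points along the section cancels the factors $\pm z$ coming from $\iota_{0*}$ and $\iota_{\infty*}$. Smoothing the nodes at these points contributes $1/(\pm z-\psi)$. Summing over the trees, virtual localization gives
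$$(\Sh a,b)=\sum_Fq^{\Phi(F)}\int_F\frac{\gamma_F}{e_F}\,\big((La)|_F\big)\big|_{\lambda\to\lambda-z}\,\big((Lb)|_F\big)\big|_{z\to-z}.$$
Since $L^{-1}$ is the adjoint of $L|_{z\to-z}$, this is \eqref{eq:shift}.
\end{proof}

\begin{rmk}\label{rmk:shift}
Formula \eqref{eq:shift} has the following consequences.
\begin{itemize}[leftmargin=*]
\item The operator $\Sh$ commutes with $\theta$. For $a\in H$, the exponents of $q$ in $\Sh a$ are at least $\Phi(F_-)$.
\item The reversed action gives an inverse of $\Sh$, which also has polynomial coefficients. The power $\Sh^k$ satisfies \eqref{eq:shift} with $q^{k\Phi(F)}$, with $\prod_j[\xi_j+w_j\lambda;kw_j]$, and with $\lambda\to\lambda-kz$.
\item Call $M$ {\em normalized} if $c_1=N[\omega]$, so that $\omega(\pi_2(M))=\Z$. Two constant sections of $Y$ differ by a spherical class of $M$, so the differences $\Phi(F)-\Phi(F')$ are then integers. The equivariant first Chern class differs from $Nx$ by a multiple of $\lambda$. Hence $N\Phi(F)+\sum_jw_j$ does not depend on $F$, and
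\begin{equation}\label{eq:sum}
\sum_{F_-}|w_j|+\sum_{F_+}|w_j|=N\big(\Phi(F_+)-\Phi(F_-)\big).
\end{equation}
Give $H^{2j}$ degree $j$, give $z$ degree $1$ and give $q$ degree $N$. Then $\Sh$ is homogeneous of degree $N\Phi(F)+\sum_jw_j$. In particular, $\Sh a$ is a finite sum.
\end{itemize}
\end{rmk}

The following device recovers weights from products of the symbols $[y;w]$. Set $z=1$. For an invertible element $\rho$ of $H^{\ev}(F)\otimes K$ and a coset $t\in\C/\Z$, define
$$\delta_t(\rho)=\sum_{\lambda_0\in t}\operatorname{Res}_{\lambda=\lambda_0}\,e^{\lambda_0-\lambda}\,\frac{d\rho}{\rho}\ \in H^{\ev}(F).$$

\begin{lemma}\label{lemma:delta}
The map $\delta_t$ takes products to sums. It vanishes on constants and on quotients $\rho(\lambda)/\rho(\lambda-1)$. For $\eta\in H^2(F)$, $w\in\Z\setminus\{0\}$ and $d\in\C$,
$$\delta_t\big([\eta+w\lambda+d;w]\big)=\begin{cases}\sgn(w)\,e^{\eta/w}&\text{if } wt+d\in\Z,\\0&\text{otherwise.}\end{cases}$$
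\end{lemma}

\begin{proof}
The first two assertions are clear. A factor $\eta+w(\lambda-\lambda_0)$ contributes the residue $e^{\eta/w}$ at $\lambda_0$. For the $|w|$ linear factors of $[\eta+w\lambda+d;w]$, the numbers $w\lambda_0+d$ are consecutive integers. So the points $\lambda_0$ represent each coset $t$ with $wt+d\in\Z$ exactly once.
\end{proof}

By the splitting principle, Lemma \ref{lemma:delta} also computes $\delta_t(\gamma_F)$. Finally, we need a special case of a vanishing theorem of Hattori \cite{hattori}.

\begin{theorem}\label{thm:hattori}
If $M$ is a simply connected closed Hamiltonian $S^1$-space and $c_1=Nx$ with $x$ integral, then $\int_Me^{-jx}\Td(M)=0$ for all integers $j$ with $0<j<N$.
\end{theorem}

\section{Some properties of rational curves through a point}\label{sec:curves}

\subsection{Existence}
For $a\in H^*(M)$, let $\Per(a)$ be the component in $H^0(M)$ of $La$ at $\lambda=0$. Equivalently, it is the value at $\lambda=0$ of $(La)|_p$, for any fixed point $p$ and any equivariant lift of $a$. We extend $\Per$ linearly in $q$ and $z$. By \eqref{eq:ode},
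\begin{equation}\label{eq:per}
\Per(\theta a)=zq\partial_q\Per(a).
\end{equation}

Let $-u_j<0$ be the weights at $F_+$, and let $k\ge1$. Apply \eqref{eq:shift} for $\Sh^k$ to $a=1$, and restrict to a point of $F_+$. The lowest term is $q^{k\Phi(F_+)}\prod_j[-u_j\lambda;-ku_j]$. Setting $\lambda=0$, we obtain
\begin{equation}\label{eq:lead}
\Per(\Sh^k1)=\frac{q^{k\Phi(F_+)}}{\prod_j(ku_j)!\,z^{ku_j}}+\text{higher powers of }q .
\end{equation}

\begin{theorem}\label{thm:mori}
In the ordinary quantum cohomology of $M$, the product $x*\pt$ has a non-zero term $q^E$ with $0<E\le\max\Phi-\min\Phi$. Consequently, part {\rm(1)} of the Main Result holds.
\end{theorem}

\begin{proof}
Assume that $\Phi(F_-)=0$, and put $D=\Phi(F_+)$. Write $\Per(a)=(a,\varphi)$, where $\varphi=\pt+\sum_{E>0}\varphi_Eq^E$.

The series $\Sh1$ has non-negative exponents, and its coefficients are polynomial in $z$. If $\varphi_E$ vanished for all $0<E\le D$, the coefficient of $q^D$ in $\Per(\Sh1)$ would therefore be a polynomial in $z$. By \eqref{eq:lead} it is a non-zero multiple of a negative power of $z$. So there is a least $E>0$ with $\varphi_E\ne0$, and $E\le D$.

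Equation \eqref{eq:per} says that $x*\varphi=zq\partial_q\varphi$. Hence the coefficient of $q^E$ in $x*\pt$ is $(zE-x\cup{})\varphi_E$. This is non-zero because $x\cup{}$ is nilpotent.

By the divisor axiom, $\langle\pt,a\rangle_A\ne0$ for some homogeneous $a$ and some $A$ of area $E$. The dimension formula gives $a\in H^{2c_1(A)-2}(M)$, and the fundamental class axiom excludes $a\in H^0(M)$. Thus $2\le c_1(A)\le n+1$.
\end{proof}

\subsection{The extremal case}

\begin{definition}
The {\em length} of $M$ is the least value of $c_1(A)$ over the classes $A\ne0$ for which some invariant $\langle\pt,a,b\rangle_A$ is non-zero.
\end{definition}

The length is positive, by the dimension formula and the fundamental class axiom. It is a multiple of $N$, and it is at most $n+1$ by Theorem \ref{thm:mori}. The following lemma is well known.

\begin{lemma}\label{lemma:pi1}
If $M$ is positive monotone and some invariant $\langle\pt,\pt,a\rangle_A$ is non-zero, then $\pi_1(M)$ is finite.
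\end{lemma}

\begin{proof}
Consider the spheres in class $A$ whose first marked point maps to a given point $p$, and whose third marked point maps to a cycle dual to $a$. Evaluation at the second marked point is a $2n$-dimensional pseudocycle of non-zero degree. Lifting the spheres through a fixed lift of $p$, we lift this pseudocycle to the universal cover. By Gromov compactness the lift has relatively compact image. If the cover were non-compact, the degree would be zero.
\end{proof}

\begin{theorem}\label{thm:length}
If $M$ has length $n+1$, then $M$ is positive monotone, $\pi_1(M)$ is finite and $H^*(M)=\C[x]/(x^{n+1})$.
\end{theorem}

\begin{proof}
By the hypothesis and the dimension formula, $y*\pt=f_y\cdot1$ for every $y\in H^2(M)$, where $f_y$ is a scalar series. Theorem \ref{thm:mori} gives $f_x\ne0$. Associativity gives $f_x\,y=f_y\,x$, so $b_2(M)=1$. Some class has positive area and positive Chern number, so $M$ is positive monotone. Hence $x*\pt=\nu q^E$ with $\nu\ne0$, where $E$ is the area of the classes of Chern number $n+1$. Lemma \ref{lemma:pi1} shows that $\pi_1(M)$ is finite.

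Let $a$ be a class of positive degree. By the hypothesis, $\pt*a=a'q^E+\text{(higher powers)}$ for some $a'\in H^*(M)$. The coefficient of $q^E$ in the identity $x*(\pt*a)=\nu q^Ea$ reads $x\cup a'=\nu a$. So every class of positive degree is divisible by $x$.
\end{proof}

\begin{corollary}\label{cor:width}
If $c_1=[\omega]$, the Gromov width of $M$ is at most $n+1$. Moreover, $M$ is simply connected and has the rational cohomology ring of $\CP^n$ in each of the following cases:
\begin{itemize}[leftmargin=*]
\item $N=n+1$;
\item for some compatible $J$, every non-constant $J$-holomorphic sphere has Chern number at least $n+1$;
\item $c_1=[\omega]$ and the Gromov width of $M$ is greater than $n$.
\end{itemize}
\end{corollary}

\begin{proof}
By Gromov's argument \cite{gromov}, a non-zero invariant through a point in class $A$ bounds the width by $\omega(A)$. This gives the first claim. In each of the three cases the length is $n+1$, so Theorem \ref{thm:length} applies. The universal cover is then a closed Hamiltonian $S^1$-space satisfying the same hypothesis. Both spaces have Euler characteristic $n+1$, so the cover is trivial.
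\end{proof}

\section{Spaces with minimal Chern number $n+1$}\label{sec:proj}

Throughout this section $N=n+1$. By Corollary \ref{cor:width}, $M$ is simply connected, and we may scale $\omega$ so that $x$ generates $H^2(M;\Z)$. Then $M$ is normalized, and $x*\pt=\nu q$ for a non-zero integer $\nu$. Assume that $\Phi(F_-)=0$, and put
$$D=\Phi(F_+),\qquad\mu=\nu\int_Mx^n.$$

The $\C[\lambda]$-algebra $H$ is generated by $x$. By localization, $\Phi$ takes different values on different fixed components, and each $H^*(F)$ is generated by $h$. Thus $H=\C[\lambda,x]/(P)$, where
$$P(x)=\prod_{i=0}^n(x+a_i\lambda)$$
and the list $a_0,\dots,a_n$ contains each integer $\Phi(F)$ exactly $\dim_\C F+1$ times.

\begin{lemma}\label{lemma:mu}
We have $\mu=\pm1$. Moreover, for every fixed component $F$,
$$\gamma_F=\pm\prod_i[h+(a_i-a)\lambda;a_i-a],\qquad a=\Phi(F).$$
\end{lemma}

\begin{proof}
For degree reasons, $\theta^j1=x^j$ for $j\le n$, and $P(\theta)1=\mu q$. Since $qf(\theta)=f(\theta-z)q$, every element of $H[z,q]$ has the form $B(\theta)1$ with $B\in\C[\theta,\lambda,z]$. Choose $B$ such that $\Sh1=B(\theta)1$. By \eqref{eq:ode}, we have $(L1)|_F=\sum_{m\ge0}f_mq^m$, where
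$$f_m=\mu^m\Big/\prod_i[h+(a_i-a)\lambda+mz;m].$$
Formula \eqref{eq:shift} becomes
\begin{equation}\label{eq:B}
B(h-a\lambda+mz)\,f_m(\lambda)=\gamma_F\,f_{m-a}(\lambda-z).
\end{equation}

Restrict \eqref{eq:B} to a point $p\in F_-$. This determines $B(mz)$ for every $m\ge0$, and we find
$$B(\theta)=g\prod_i[\theta+a_i\lambda;a_i],\qquad g=\frac{\gamma_{F_-}|_p}{\prod_i[a_i\lambda;a_i]}.$$
Being the leading coefficient of $B$, the function $g$ is a polynomial. Its degree is $\sum_{F_-}w_j-\sum_ia_i$, so this number is non-negative. The same argument for the reversed action gives $\sum_{F_+}|w_j|\ge\sum_i(D-a_i)$. By \eqref{eq:sum}, both inequalities are equalities. Hence $g$ is a constant.

Taking $m=a$ in \eqref{eq:B}, we obtain
$$\gamma_F=g\mu^a\prod_i[h+(a_i-a)\lambda;a_i-a]$$
for every $F$. Restrict this to a point of $F_\pm$, where the weights all have the same sign, and apply $\delta_{1/u}$ for every $u\ge1$. We see that the weights and the non-zero numbers $a_i-a$ include equally many multiples of $u$. So the two lists coincide, and therefore $g\mu^a=1$ for $a=0$ and for $a=D$. Thus $g=1$ and $\mu^D=1$.
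\end{proof}

\begin{proof}[Proof of part {\rm(2)} of the Main Result]
Both $\nu$ and $\int_Mx^n$ are integers. By Lemma \ref{lemma:mu}, $\nu=\pm1$ and $\int_Mx^n=1$. Hence $x$ is invertible in quantum cohomology with coefficients in $\mathbb F_p$, for every prime $p$. Since $q$ has real degree $2n+2$, this means that
$$x\cup{}:H^j(M;\mathbb F_p)\to H^{j+2}(M;\mathbb F_p)$$
is bijective for $0\le j\le2n-1$. It follows that $H^*(M;\Z)=\Z[x]/(x^{n+1})$. The map classifying $x$ can be deformed into $\CP^n$, and it is a homotopy equivalence by Whitehead's theorem.

It remains to prove that $j!\,\ch_j(TM)=(n+1)x^j$ for $1\le j\le n$. By Theorem \ref{thm:hattori}, the polynomial $k\mapsto\int_Me^{kx}\Td(M)$ equals $\binom{k+n}{n}$. So the Todd class is that of $\CP^n$. Taking its logarithm proves the claim for even $j$.

Let $j$ be odd. Apply $\delta_{1/u}$ to the formula of Lemma \ref{lemma:mu}, and use descending induction on $u$. For each $F$ and each $u\ge1$ we get
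$$\sum_{|w_k|=u}\sgn(w_k)\,e^{\xi_k/w_k}=\sum_{|a_i-a|=u}\sgn(a_i-a)\,e^{h/(a_i-a)}.$$
Since $(\xi+w\lambda)^j=|w|^j\sgn(w)(\xi/w+\lambda)^j$, it follows that
$$\sum_k(\xi_k+w_k\lambda)^j=\sum_{a_i\ne a}(h+(a_i-a)\lambda)^j.$$
Therefore the equivariant class $j!\,\ch_j(TM)-\sum_i(x+a_i\lambda)^j$ restricts on each $F$ to a class that does not involve $\lambda$. Write it as a homogeneous polynomial $R(x,\lambda)$ of degree $j$. Then $R(x,1)$ vanishes at $-\Phi(F)$ to order at least $\min(j,\dim_\C F+1)$. There are at least two fixed components, and $\sum_F(\dim_\C F+1)=n+1$. So these orders add up to more than $j$, and $R=0$. Setting $\lambda=0$ proves the claim.
\end{proof}

\section{Hypergeometric equations and the end of the proof}\label{sec:main}

Part (4) of the Main Result is contained in the following theorem, which is also the main step towards part (3). If $b_2(M)=1$, then $M$ is positive monotone by Theorem \ref{thm:mori}, and we scale $\omega$ so that $M$ is normalized. We write $\langle\,\cdots\rangle_1$ for the sum of the invariants in the classes of area one.

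\begin{theorem}\label{thm:gap}
Suppose that $b_2(M)=1$ and $\frac{n+1}2<N\le n$, and put $r=n+1-N$. If $b_{2r}(M)=1$, then $N=n$ and $\langle\pt,x^{n-1}\rangle_1=\pm2$.
\end{theorem}

We assume these hypotheses until the theorem is proved. Thus $1\le r\le N-1$, and $H^{2N-2}(M)$ is spanned by $x^{N-1}$, by Poincar\'e duality.

Precompose the action with the $N$-fold cover of $S^1$. We can then choose $\Phi$ so that $\Phi(F)=-\frac1N\sum_jw_j\in\Z$ for all $F$. With this choice $\Sh$ has degree zero. Write $\Phi(F_-)=-\alpha<0$ and $\Phi(F_+)=\beta>0$. From now on we set $z=1$. Let
$$V=H^{\ev}[q^{\pm1}],\qquad V_j=V/(\lambda-j)V\quad(j\in\Z).$$
The operators $q$ and $\theta$ act on these spaces, with $\theta q=q(\theta+1)$. The operator $\Sh$ induces isomorphisms $V_j\cong V_{j+1}$ that commute with both.

\subsection{The ordinary differential equation}
For $0\le i\le r$, define
$$\kappa_i=\frac{\langle x^{N-1+i},x^{n-i}\rangle_1}{\int_Mx^n},\qquad Q(\theta)=\sum_{i=0}^r\kappa_i\,\theta^i(\theta+1)^{r-i}.$$

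\begin{lemma}\label{lemma:Q}
The series $\Per(x^{N-1})$ is not a polynomial, and $Q$ has no integer root. The space $\C(\theta)\otimes_{\C[\theta]}V_0$ is one-dimensional. It is spanned by $v_0=x^{N-1}$, and
\begin{equation}\label{eq:Q}
\theta^{r+1}(\theta-1)^{N-1}v_0=q\,Q(\theta)\,v_0.
\end{equation}
\end{lemma}

\begin{proof}
Since $2N>n+1$, we have $\theta a=xa+qC(a)$ for $a\in H^{\ev}(M)$, where $C$ lowers degrees by $N-1$. By induction,
\begin{equation}\label{eq:iterate}
\theta^{k+1}a=x^{k+1}a+\sum_{i=0}^k\theta^{k-i}q\,C(x^ia).
\end{equation}
The image of $C$ lies in degrees at most $r\le N-1$. If $b\in H^{2i}(M)$ with $i\le N-1$, then $\theta^{N-1-i}b=x^{N-1-i}b$ is a multiple of $v_0$. For $b=C(x^iv_0)$, pairing with $x^r$ shows that this multiple is $\kappa_iv_0$. Now take $a=v_0$ and $k=r$ in \eqref{eq:iterate}, and multiply by $(\theta-1)^{N-1}$. This gives \eqref{eq:Q}.

Taking $k=n$ in \eqref{eq:iterate} shows that every $a\in H^{\ev}(M)$ is mapped into $q\,\C[\theta]v_0$ by a non-zero polynomial in $\theta$. Suppose that $\Per(v_0)$ is a polynomial. Then, by \eqref{eq:per}, so is every $\Per(a)$. But $\Sh^k1$ has degree zero, so it involves no positive power of $q$. The exponents in $\Per(\Sh^k1)$ would then be bounded above independently of $k$, which contradicts \eqref{eq:lead}.

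Write $\Per(v_0)=\sum y_mq^m$. By \eqref{eq:Q}, we have $(m+1)^{r+1}m^{N-1}y_{m+1}=Q(m)y_m$. Infinitely many $y_m$ are non-zero, so $Q(m)\ne0$ for $m\ge1$. Next, $Q(0)=\langle x^{N-1},\pt\rangle_1$ is non-zero by Theorem \ref{thm:mori}. Finally, $\kappa_i=\kappa_{r-i}$ gives $Q(-1-\theta)=(-1)^rQ(\theta)$, which excludes negative integer roots.

No non-zero polynomial in $\theta$ kills $v_0$, because infinitely many $y_m$ are non-zero. Together with the relations above, this proves the statement on the dimension.
\end{proof}

\subsection{The equivariant differential equation}
Put $V_K=K\otimes_{\C[\lambda]}V$, and let $V_K^+\subset V_K$ be the part with non-negative powers of $q$. We consider the Mellin transform
$$\widehat V=K(\theta)\otimes_{K[\theta]}V_K.$$
The operators $q$ and $\Sh$ act bijectively on $\widehat V$, and they satisfy
$$qR(\theta,\lambda)=R(\theta-1,\lambda)q,\qquad\Sh R(\theta,\lambda)=R(\theta,\lambda-1)\Sh.$$
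We fix a homogeneous $\C[\lambda]$-basis $\{e_i\}$ of $H^{\ev}$.

\begin{lemma}\label{lemma:rank}
The space $\widehat V$ is one-dimensional over $K(\theta)$.
\end{lemma}

\begin{proof}
Let $W_d$ be the $K$-span of the elements $q^se_i$ with $s\ge0$ and $Ns+\deg e_i\le d$. Then $\theta W_{d-1}\subset W_d$. Suppose that $d>0$ and $d\equiv N-1\pmod N$. Since $2N-1>n$ and $b_{2N-2}(M)=1$, the space $W_{d-1}$ is a hyperplane in $W_d$. Applying $\theta$ to a basis of $W_{d-1}$ gives $\dim W_d-1$ relations among a basis of $W_d$, and these are independent over $K(\theta)$. So $W_d$ spans a subspace of $\widehat V$ of dimension at most one. The same then holds for $V_K^+$, and for the increasing union $V_K=\bigcup_sq^{-s}V_K^+$.

If $\widehat V$ were zero, each $e_i$ would be killed by a non-zero polynomial in $\theta$. Then $(Le_i)|_p$ would be a polynomial in $q$ for every fixed point $p$. Setting $\lambda=0$ contradicts Lemma \ref{lemma:Q}.
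\end{proof}

For a generator $v$ of $\widehat V$, define $A,B\in K(\theta)^\times$ by $v=qAv$ and $\Sh v=Bv$. Since $q$ and $\Sh$ commute,
\begin{equation}\label{eq:cocycle}
\frac{A(\theta,\lambda-1)}{A(\theta,\lambda)}=\frac{B(\theta+1,\lambda)}{B(\theta,\lambda)}.
\end{equation}
Replacing $v$ by $Rv$ multiplies $A$ by $R(\theta+1)/R(\theta)$.

\begin{lemma}\label{lemma:shape}
The generator $v$ can be chosen so that
$$A=\mu\,\frac{\prod_{k=1}^{\ell}(\theta+d_k)}{\prod_{i=1}^{\ell'}(\theta+a_i\lambda+1)},\qquad B=g\prod_{i=1}^{\ell'}[\theta+a_i\lambda;a_i],$$
where $\mu\in\C^\times$, $d_k\in\C$ and $g\in K^\times$, and the following hold.
\begin{enumerate}[label=\rm(\roman*),leftmargin=*]
\item Each $a_i$ is a value of $\Phi$ on the fixed set. The number $s_\pm$ of indices $i$ with $a_i=\Phi(F_\pm)$ is at most $\dim_\C F_\pm+1$.
\item Exactly $\deg Q$ of the $d_k$ are not integers, $\ell'-\ell=N+r-\deg Q$, and $\mu$ is the leading coefficient of $Q$.
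\end{enumerate}
\end{lemma}

\begin{proof}
{\em Step 1: linear factors.} Consider the irreducible factors of $A$ that involve $\theta$, up to integer translation in $\theta$. By \eqref{eq:cocycle}, the map $\lambda\mapsto\lambda-1$ permutes the finitely many classes of non-zero total multiplicity. A factor in such a class is thus invariant under a translation by an integer vector with non-zero $\lambda$-component, and so it is linear. After changing $v$, we have
$$A=\mu\,\frac{\prod_k(\theta+b_k\lambda+d_k)}{\prod_i(\theta+a_i\lambda+d_i')},\qquad a_i,b_k\in\Q,$$
where no zero differs from a pole by an integer. By \eqref{eq:cocycle}, the factor $\mu\in K$ is periodic, hence constant.

We identify $\widehat V$ with $K(\theta)$ by means of $v$. Then
\begin{equation}\label{eq:qaction}
q\cdot R=\frac{R(\theta-1)}{A(\theta-1)},\qquad q^{-1}\cdot R=R(\theta+1)A(\theta).
\end{equation}

{\em Step 2: the poles.} Let $\tau\in K$ be a pole of $A$, and let $s$ be the total order of the poles in $\tau+\Z$. Let $I\subset K(\theta)$ be the image of $V_K^+$. For $m\in\Z$, let $o(m)$ and $o'(m)$ be the least orders at $\theta=\tau+m$ of the elements of $I$ and of $qI$.

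The space $I$ is generated over $K[q]$ by finitely many functions, and $A$ has no zero in $\tau+\Z$. So \eqref{eq:qaction} shows that $o(m)$ is finite, that $o(m)=0$ for $m\ll0$, and that $o(m)\le0$ for $m\gg0$. It also shows that $o'(m)-o(m-1)$ is the order of the pole of $A$ at $\tau+m-1$. Summing over a long interval, we obtain
$$\sum_m\big(o'(m)-o(m)\big)\ge s.$$

On the other hand, let $\chi$ be the minimal polynomial of $x\cup{}$ on $K\otimes H^{\ev}$. Then $\chi(\theta)I\subset qI$, so $o'(m)-o(m)$ is at most the order of $\chi$ at $\tau+m$. By localization the roots of $\chi$ are the elements $-\Phi(F)\lambda$, and $-\Phi(F_\pm)\lambda$ has multiplicity $\dim_\C F_\pm+1$. This proves (i). It also shows that the $d_i'$ are integers, so we may take them to be $1$.

{\em Step 3: the zeros.} Suppose that some $b_k\ne0$, and put $\tau=-b_k\lambda-d_k$. Choose a basis element $e_i$ whose image $R\in K(\theta)$ is non-zero. For every $j\in\Z$, the element $\Sh^je_i$ has degree at most $n$, so it involves only powers $q^s$ with $s\le1$. Since $A$ has no pole in $\tau+\Z$, formula \eqref{eq:qaction} gives an $m_0$, independent of $j$, such that $\Sh^je_i$ has no pole at $\tau+m$ for $m>m_0$.

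Now $\Sh^je_i=R(\theta,\lambda-j)B_j$, where
$$\frac{B_j(\theta+1)}{B_j(\theta)}=\frac{A(\theta,\lambda-j)}{A(\theta,\lambda)}.$$
Take $j$ divisible by the denominators of $b_1,\dots,b_\ell$, with $b_kj$ large and positive. The last equation determines $B_j$ up to a factor in $K$. Solving it one linear factor at a time shows that $B_j$ has poles at $\tau+1,\dots,\tau+b_kj$. The number of zeros of $R(\theta,\lambda-j)$ does not depend on $j$, so we have a contradiction. Hence all $b_k$ vanish, and \eqref{eq:cocycle} gives the formula for $B$.

{\em Step 4: specialization.} Let $u\in V$ have non-zero image in $\widehat V$. Clearing denominators gives identities $R_1u=qR_2u$ and $R_i'e_i=R_i''u$ in $V$. Their coefficients lie in $\C[\theta,\lambda]$, and $R_1$, $R_2$ and the $R_i'$ are non-zero. These polynomials stay non-zero at $\lambda=j$ for all but finitely many $j\in\Z$. For such $j$, the element $u$ generates $\C(\theta)\otimes V_j\cong\C(\theta)\otimes V_0$. By Lemma \ref{lemma:Q}, for a general integer $j$ there is therefore $R\in\C(\theta)^\times$ with
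$$A(\theta,j)=\frac{Q(\theta)}{(\theta+1)^{r+1}\theta^{N-1}}\cdot\frac{R(\theta+1)}{R(\theta)}.$$
Compare degrees, leading coefficients and divisors modulo $\Z$. Since $Q$ has no integer root, this proves (ii).
\end{proof}

\subsection{The weights at the extrema}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $F=F_\pm$ and $a=\Phi(F)$. To $u\in V_K$ associate the sequence of coefficients of $(Lu)|_F$. By \eqref{eq:ode}, the operator $\theta$ multiplies the $m$-th coefficient by $m+h-a\lambda$. Hence these coefficients are defined for every $u\in\widehat V$, once $m$ is large. Those of $v$ are elements $f_m\in H^{\ev}(F)\otimes K$, and they satisfy
$$f_{m+1}=A(m+h-a\lambda)f_m,\qquad\gamma_F\,f_m(\lambda-1)=B(m+a+h-a\lambda)\,f_{m+a}(\lambda).$$

By the first relation, the restrictions of the $f_m$ to a point of $F$ are either all zero or all non-zero for large $m$. In the first case every $(Le_i)|_p$ would be a polynomial, contrary to Lemma \ref{lemma:Q}. So $f_m$ is invertible for large $m$. Fix such an $m$. Substituting Lemma \ref{lemma:shape} into the two relations gives
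\begin{equation}\label{eq:gamma}
\gamma_F=g\,\mu^a\,\frac{\prod_i[h+(a_i-a)\lambda+m;a_i-a]}{\prod_k[h-a\lambda+d_k+m-1;-a]}\cdot\frac{f_m(\lambda)}{f_m(\lambda-1)}.
\end{equation}

Let $W$ be the list of the absolute values of the weights at $F_-$ and at $F_+$. Let $U$ be the list of the non-zero numbers among the $a_i+\alpha$ and the $\beta-a_i$. The entries of $U$ are positive integers not exceeding $\alpha+\beta$. Apply $\delta_t$ to \eqref{eq:gamma} at a point of $F_-$ and at a point of $F_+$, and subtract. The unknown factor $g$ cancels, and for every $t\in\C/\Z$ we get
\begin{multline}\label{eq:count}
\#\{w\in W:wt\in\Z\}+\#\{k:\alpha t+d_k\in\Z\}+\#\{k:d_k-\beta t\in\Z\}\\=\#\{u\in U:ut\in\Z\}.
\end{multline}
Sum this over all $t$ and use \eqref{eq:sum}. The result is $(N+\ell)(\alpha+\beta)=\ell'(\alpha+\beta)$. By Lemma \ref{lemma:shape}(ii), it follows that $\deg Q=r$. So exactly $r$ of the $d_k$ are not integers.

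Consider one of these. By \eqref{eq:count}, every solution $t$ of $\alpha t+d_k\in\Z$ has finite order at most $\alpha+\beta$. So $d_k$ has some finite order $d\ge2$ in $\C/\Z$. There is then a solution of order $d\alpha$, because $(\Z/d\alpha)^\times\to(\Z/d)^\times$ is onto. Hence $d\alpha\le\alpha+\beta$, and in the same way $d\beta\le\alpha+\beta$. We conclude that $\alpha=\beta$, and that each non-integer $d_k$ lies in $\frac12+\Z$. Equation \eqref{eq:count} also shows that no entry of $W$ exceeds $2\alpha$.

Let $E_\pm$ be the summand of weight $\mp2\alpha$ in the normal bundle of $F_\pm$. Apply $\delta_t$ to \eqref{eq:gamma} with $t=1/(2\alpha)$, and rescale $H^{2j}(F_\pm)$ by $(\mp2\alpha)^j$. This gives
$$\ch(E_\pm)=s_\mp e^h-re^{2h}\mp\delta_t(g),\qquad\delta_t(g)\in\Z.$$
Therefore
\begin{equation}\label{eq:chern}
c(E_\pm)=\frac{(1+h)^{s_\mp}}{(1+2h)^r},\qquad\rk E_++\rk E_-=s_++s_--2r.
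\end{equation}

We use two facts about the Taylor coefficients $p_j$ of $f(h)=(1+h)^s/(1+2h)^r$, for $s\ge0$.
\begin{itemize}[leftmargin=*]
\item No two consecutive coefficients vanish. Indeed, the equation
$$(1+h)(1+2h)f'=\big(s(1+2h)-2r(1+h)\big)f$$
expresses $p_{j+1}$ linearly in $p_j$ and $p_{j-1}$, and $f$ is not a polynomial.
\item If $j\ge0$ and $j>s-r$, then $p_j\ne0$. Indeed, $f$ is the sum of a polynomial of degree at most $s-r$ and of $2^{-s}\sum_{i=1}^r\binom{s}{r-i}(1+2h)^{-i}$. In each $(1+2h)^{-i}$, the coefficient of $h^j$ has sign $(-1)^j$.
\end{itemize}
Since $h$ is a symplectic class, $h^j\ne0$ on $F_\pm$ for $j\le\dim_\C F_\pm$. By Lemma \ref{lemma:shape}(i), this includes all $j\le s_\pm-1$. The first fact therefore gives $\rk E_\pm\ge s_\pm-2$.

Suppose that $r\ge2$. By symmetry, assume that $s_-\ge s_+$. The second fact, with $j=s_--1$, gives $\rk E_-\ge s_--1$. (If $s_-=0$, this is trivial.) So the two ranks add up to at least $s_++s_--3$, which contradicts \eqref{eq:chern}. Hence $r=1$, that is, $N=n$.

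It remains to compute $\mu$. One of the $d_k$ lies in $\frac12+\Z$, and the other $\ell-1$ are integers. So \eqref{eq:count} says that, as formal sums of positive integers,
$$U=W+2\{2\alpha\}+2(\ell-2)\{\alpha\}.$$
Thus
$$\prod_{u\in U}u^u=4^{2\alpha}\alpha^{2\alpha\ell}\prod_{w\in W}w^w.$$
Now divide \eqref{eq:gamma} at a point of $F_-$ by \eqref{eq:gamma} at a point of $F_+$, and compare leading coefficients in $\lambda$. This gives
$$\prod_{w\in W}w^w=|\mu|^{-2\alpha}\alpha^{-2\alpha\ell}\prod_{u\in U}u^u.$$
Hence $|\mu|=4$. By Lemma \ref{lemma:shape}(ii), $\mu=\kappa_0+\kappa_1=2\langle\pt,x^{n-1}\rangle_1$, which is a rational number. The theorem follows.
\end{proof}

\subsection{Quadrics}
Only part (3) of the Main Result is left. We first determine the cohomology ring.

\begin{lemma}\label{lemma:quadric}
Let $M$ be normalized with $N=n\ge3$, and suppose that $x*\pt=\nu qx$ with $\nu\ne0$. Then $\pi_1(M)$ is finite. Moreover, $H^*(M)$ is spanned by the powers of $x$ and at most one further class $y$. If $y$ is present, then $n$ is even, $y\in H^n(M)$, $xy=0$ and $y^2\ne0$.
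\end{lemma}

\begin{proof}
Set $q=1$, so that quantum cohomology is graded by real degree modulo $2n$. Its part of degree zero is spanned by $1$ and $\pt$. By the fundamental class axiom, $\pt*\pt$ is a multiple of $1$. Multiplying by $x$ shows that $\pt*\pt=\nu^2$. So $\pi_1(M)$ is finite by Lemma \ref{lemma:pi1}.

The idempotents $\epsilon_\pm=\frac12(1\pm\pt/\nu)$ split quantum cohomology into two orthogonal graded algebras $R_\pm$, with $x\in R_+$. Each has a one-dimensional part of degree zero and a non-degenerate Poincar\'e pairing. So every non-zero homogeneous element of $R_\pm$ is invertible in $R_\pm$. Elements of odd degree have square zero, so there are none. Each graded piece has dimension at most one. Thus $R_+$ has dimension $n$ and is generated by $x$, while $R_-$ has dimension $m$ for some divisor $m$ of $n$. If $m\ge2$, then $R_-$ is generated by a class $y\in H^{2n/m}(M)$ whose $m$-th quantum power is $\epsilon_-$. Restoring $q$, we have
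$$x*y=0,\qquad y*y^{m-1}=\tfrac12(q-\pt/\nu),$$
and the lower quantum powers of $y$ are classical for degree reasons.

It suffices to exclude $m\ge3$. Define $T$ by
$$(T(b,c),e)=\sum_{A\ne0}\langle y,b,c,e\rangle_A\,q^{\omega(A)}.$$
The divisor axiom gives $T(x,b)=q\partial_q(y*b)$ for $b\in H^*(M)$. Associativity of the big quantum product, to first order in the direction $y$, reads
$$T(x*b,c)+T(x,b)*c=T(x,b*c)+x*T(b,c).$$
If $m\ge3$, take $b=y$ and $c=y^{m-2}$. The left side vanishes, and the right side is $\frac q2+x*T(b,c)$. Setting $q=1$ and multiplying by $\epsilon_-$ gives $\epsilon_-=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of part {\rm(3)} of the Main Result]
Normalize $M$. By Theorem \ref{thm:mori}, the product $x*\pt$ is a non-zero element of $qH^2(M)$. So Lemma \ref{lemma:quadric} applies, and the universal cover $\widetilde M$ is a closed Hamiltonian $S^1$-space.

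On $\widetilde M$, the product $x*\pt$ is again non-zero. It is invariant under deck transformations, so it is a multiple of $qx$. Hence Lemma \ref{lemma:quadric} applies to $\widetilde M$ as well. Both Euler characteristics lie in $\{n+1,n+2\}$, so $M$ is simply connected.

It follows that $x$ generates $H^2(M;\Z)$ and that $\nu$ is an integer. Theorem \ref{thm:gap} gives $\nu\int_Mx^n=\pm2$. By Theorem \ref{thm:hattori}, the polynomial $k\mapsto\int_Me^{kx}\Td(M)$ vanishes at $-1,\dots,-(n-1)$. Its roots are symmetric about $-n/2$, so the last root is $-n/2$. Evaluating at $k=0$ shows that the Todd genus equals $\frac12\int_Mx^n$. Since the Todd genus is an integer, $\int_Mx^n=2$ and the Todd genus is one. In particular, $c_1^n[M]=2n^n$.

If $n$ is odd, Lemma \ref{lemma:quadric} gives $H^*(M)=\C[x]/(x^{n+1})$. If $n$ is even, the intersection form is unimodular and $x^{n/2}$ has square $2$. So $b_n(M)>1$, and the class $y$ is present. In both cases $H^*(M)$ is the cohomology ring of the quadric.
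\end{proof}

\end{document}
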